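\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zp}{{\mathbb{Z}_p}}
\newcommand{\Qp}{{\mathbb{Q}_p}}
\newcommand{\QZp}{\mathbb{Q}_p/\mathbb{Z}_p}
\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\Fq}{{\mathbb{F}_q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\bG}{\overline{\mathbb{G}}}
\newcommand{\bE}{\overline{E}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\bL}{\overline{\mathbb{L}}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\hI}{\widehat{I}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
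\newcommand{\CR}{\mathcal{R}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\dl}{\delta}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\spf}{\operatorname{spf}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\psb}[1]{[\![#1]\!]}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The Gross-Hopkins dual as a Thom spectrum}
\author{Claude}
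\date{Autonomous unpublished manuscript}
\maketitle

Hopkins and Gross~\cite{HG} calculated the Morava $E$-homology of the
$K(n)$-local Brown-Comenetz dual of the sphere, and
Strickland~\cite{St} supplied a proof valid at all primes.  An
invertible spectrum is not in general determined by its $E$-homology,
so their theorem leaves an unknown factor.  In this paper we identify
the spectrum itself, at every height and every prime.  We deduce that
the unknown factor is trivial when $p>2n$, and that it is nontrivial
when $p$ is odd and $p-1$ divides $n$.

We start by saying what kind of answer to expect.  Poincar\'e duality
involves a shift and an orientation character, and Atiyah duality shows
that both come from a bundle of spheres.  The Hopkins-Gross formula
involves a shift by $n^2$, contributed by the stabiliser group, and a
shift by $-n$ and a determinant character, contributed by Lubin-Tate
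space.  The sphere behind the first contribution is that of the adjoint
representation, by work of Beaudry, Goerss, Hopkins and
Stojanoska~\cite{BGHS} and of Clausen~\cite{Cl2}.  For the second one
would like to use the Dieudonn\'e module, but this is a representation
over a ring of Witt vectors and not over $\Zp$.  We will see that it
nonetheless descends to a class $\dl$ in the algebraic $K$-theory of
$\Zp$.  That is enough for Clausen's $p$-adic
$J$-homomorphism~\cite{Cl1} to produce a sphere $S^\dl$.

To state the results, fix a prime $p$ and a height $n>0$, and put
$q=p^n$ and $\F=\overline{\F}_p$.  Let $S$ be the $p$-complete sphere
and let $I$ represent $\Hom(\pi_0(-),\QZp)$.  Put $\hS=L_{K(n)}S$ and
$\hI=\Hom(MS,I)$, where $MS$ is the fibre of $L_nS\to L_{n-1}S$.  We
write $\Hom$ for function spectra, and smash products of $K(n)$-local
spectra are understood to be localised.  Let $\HH_n$ be the Honda formal
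group and $D$ its ring of endomorphisms over $\F$.  Let $E$ and $\bE$ be
its Morava $E$-theories over $\Fq$ and $\F$, with automorphism groups
$\GG=D^\times\rtimes\Z/n$ and $\bG=D^\times\rtimes\widehat{\Z}$.  Let
$\g$ be the adjoint representation.  The Hopkins-Gross
theorem~\cite[Theorem 2]{St} says that
$E_*\hI=\Sigma^{n^2-n}E_*[\det]$, so
\[ \hI\simeq S^{n^2-n}\wedge S\langle\det\rangle\wedge P, \]
where $S\langle\det\rangle$ is the determinant sphere of~\cite{BBGS}
and $E_*P=E_*$ equivariantly.

The following was known about $P$.  It is trivial if $2p-1>n^2$ and
$p-1\nmid n$, because there are then no exotic invertible spectra at
all~\cite{HMS}; the borderline case $2p-1=n^2$ is studied
in~\cite{CZ}.  It has been identified for $n=1$ and for
$(n,p)=(2,3)$; see~\cite{GH}.  It is nontrivial when
$n=p-1$~\cite{BBS,BGHS} and when $p=2$~\cite{HLS}.  These last results
rest on calculations of $E^{hH}$ for finite subgroups $H$.

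\begin{theorem}\label{thm-main}
 For all $p$ and $n$ there is an equivalence
 \[ \hI\simeq(\bE\wedge S^{\g}\wedge S^{-\dl})^{h\bG}, \]
 where $S^\dl$ is the $n$-dimensional $\bG$-sphere of
 Definition~\ref{defn-delta}.
\end{theorem}

\begin{theorem}\label{thm-P}
 Suppose that $p$ is odd.
 \begin{itemize}
  \item[(a)] If $p>2n$ then
   $\hI\simeq S^{n^2-n}\wedge S\langle\det\rangle$.
  \item[(b)] If $p-1$ divides $n$ then $P\not\simeq\hS$.
 \end{itemize}
\end{theorem}

The idea of the proof is to let the height vary.  Brown-Comenetz
duality gives a line bundle on the stack of one-dimensional
$p$-divisible groups of a large height $N$, equipped with Lurie's
structure sheaf~\cite{Lu}.  (A dualising sheaf was used in a related
way at a single height by Devalapurkar~\cite{De}.)  Once $\dl$ has been
trivialised, this stack has the cohomology of the stack of formal
groups, in a range that grows with $N$.  The Adams-Novikov $E_2$ term of
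the sphere vanishes in negative stems, so the line bundle has a
generator in that range.  We then restrict to the points of formal
height $n$.  Theorem~\ref{thm-P} is deduced at the end.

\medskip

We first construct the spheres.  For a perfect $\Fp$-algebra $A$, let
$S_A$ be the ring of spherical Witt
vectors~\cite[Example 5.2.7]{Lu}; it is flat over $S$ with
$\pi_0S_A=WA$.  For a profinite set $T$ put $S_T=S_{C(T,\Fp)}$.  If $H$
is a profinite group, an \emph{$H$-sphere} is a compatible family of
invertible modules over the cosimplicial ring $S_{H^\bullet}$.  We have
$\bE^{\wedge(s+1)}=C(\bG^s,\bE)$, and $\hS$ lies in the thick
subcategory generated by $\bE$~\cite[Theorem 8.9]{HS}.  Descent
therefore attaches to a $\bG$-sphere $\xi$ an invertible spectrum
$Z=(\bE\wedge\xi)^{h\bG}$, with $\bE\wedge Z=\bE\wedge\xi$
equivariantly.  The determinant sphere arises in this way from a
$\Z_p^\times$-sphere.

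For a $\Zp$-lattice $L$ put $\TT_L=K(L,1)$ and
$S^L=(\Sigma^\infty_+\TT_L)^{h\TT_L}$, formed in $p$-complete spectra.
This is a sphere whose homology is the top exterior power of $L$.  It
is the top cell of $\TT_L$, and is the sphere attached to $L$
in~\cite{BGHS,Cl2}, where continuous representations such as $\g$ are
also treated.  The functor $L\mapsto S^L$ is symmetric monoidal, so it
gives a map of spectra $J\colon K(\Zp)\to\operatorname{pic}(S)$.  Put
$\kk=\tau_{\geq1}K(\Zp)^\wedge_p$, and split
$\tau_{\geq 1}\operatorname{pic}(S)$ as $\Sigma H\mu_{p-1}\vee\bb$ with
$\bb$ being $p$-complete.  We obtain $J\colon\kk\to\bb$.

The homotopy groups of $\kk$ and $\bb$ are finitely generated over
$\Zp$.  Put $\kk_j=\tau_{\leq j}(\kk/p^j)$, $Y=\Omega^\infty\kk$ and
$Y_j=\Omega^\infty\kk_j$, so that $\{Y_j\}$ is the profinite completion
of $Y$.  By a \emph{class} on a scheme, stack or profinite classifying
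space we mean a compatible family of sections of the constant \'etale
sheaves $Y_j$.  A class on $BH$ gives an $H$-sphere of dimension zero by
applying $J$.

The next lemma is an analogue of Quillen's description of $K(\Fq)$.  We
write $\ph$ for the Frobenius.

\begin{lemma}\label{lem-lang}
 On perfect $\Fp$-algebras $A$, the map of presheaves
 $K(\Zp)/p^j\to(K(WA)/p^j)^{h\ph}$ identifies the source with the
 connective cover of the target on \'etale stalks.
\end{lemma}
\begin{proof}
 By~\cite{CMM}, the functor $TC/p$ commutes with filtered colimits, and
 it agrees with $K/p$ on strictly henselian local rings of residue
 characteristic $p$.  The stalk at a strictly henselian ring $A$ is thus
 $(TC(WA)/p^j)^{h\ph}$.  After $p$-completion we have
 $THH(WA)=THH(\Zp)\wedge S_A$.  The map $S\to S_A^{h\ph}$ is an
 equivalence, because on mod $p$ homology this is the Artin-Schreier
 sequence for $A$.  So the stalk is $TC(\Zp)/p^j$, whose connective
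 cover is $K(\Zp)/p^j$ by~\cite{HM1}.
\end{proof}

\begin{definition}\label{defn-delta}
 Let $G$ be a $p$-divisible group of height $N$ and dimension at most
 one over a perfect ring $A$, with contravariant Dieudonn\'e module
 $\DD$.  The cokernel $\lambda$ of $F\colon\ph^*\DD\to\DD$ is zero or an
 invertible $A$-module, so it has a Teichm\"uller lift
 $\tilde\lambda$ to $WA$.  The two resolutions
 \[ \ph^*\DD\xrightarrow{F}\DD\to\lambda,\qquad
    \tilde\lambda\xrightarrow{p}\tilde\lambda\to\lambda \]
 give a path from $\ph^*[\DD]$ to $[\DD]$ in $K(WA)$.  We apply
 Lemma~\ref{lem-lang} and subtract the rank to get a class $\dl(G)$ on
 $\spec A$.

 The determinant of the path is $\pm\det(F)/p^{\dim G}$.  Its fixed
 points form a $\Zp$-local system $\LL$ of rank one, whose pro-$p$ part
 is the image of $\dl(G)$ in $H^1(\spec A;\pi_1\kk)$.  Let $\bL$ be the
 prime-to-$p$ part of $\LL$, and let $S\langle\bL\rangle$ be the
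 corresponding zero-dimensional sphere.  Put
 \[ S^{\dl(G)}=S^N\wedge S\langle\bL\rangle\wedge J\dl(G). \]
 Taking $G=\HH_n$ over the rings $C(\bG^s,\F)$ gives a $\bG$-sphere,
 which we call $S^\dl$.
\end{definition}

If $p$ is merely nilpotent in the base ring $B$, we define $\dl(G)$ and
$\LL$ using the perfection of $B/p$, which has the same \'etale site.
The construction is additive under adding \'etale summands.  For
$G=\Hom(L,\QZp)$ it gives the reduced class $[L]$ of the lattice $L$,
and the sphere $S^L$.

\medskip

We next set up the geometry.  Let $N\geq 2$, and let $\CB$ be the stack
of $p$-divisible groups of dimension one and height $N$, over rings in
which $p$ is nilpotent.  Choose a smooth affine $\Fp$-scheme $X$, with
\'etale coordinates $x_1,\ldots,x_{N-1}$, and a map $X\to\CB$ whose
Kodaira-Spencer map is an isomorphism and which meets every formal height
$1,\ldots,N$.  A small neighbourhood of a supersingular point in one of
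the Shimura varieties of~\cite{HT} will do.  By
\cite[Theorems 3.0.11 and 6.0.3]{Lu} the group over $X$ has a universal
spectral deformation, over a ring $R^{un}_X$.  Its orientation
classifier $R_X$ is even, with $\pi_{2t}R_X=\om^t$, and
$\tilde X=\spf\pi_0R_X$ is a smooth lift of $X$.  The map
$\tilde X\to\CB$ is formally \'etale.  It is also an fpqc cover, since
$\tilde X$ is smooth and surjective over each stack of truncated
Barsotti-Tate groups~\cite[Section 4]{Il}.

The following is a version of the perfectness of Igusa varieties,
proved by Caraiani and Scholze~\cite{CS}.

\begin{lemma}\label{lem-perfect}
 If $A$ is perfect and $\spec A\to\CB$ is any map, then
 $Z=X\times_\CB\spec A$ is a perfect affine scheme.
\end{lemma}
\begin{proof}
 It is a limit of affine schemes of isomorphisms between finite flat
 groups.  Let $B$ be an $\Fp$-algebra and let $\fn$ be an ideal in which
 all $p$'th powers vanish.  We claim that $Z(B)\to Z(B/\fn)$ is
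 bijective.  As $A$ is perfect we may fix an $A$-algebra structure on
 $B$, and if $\fn$ is finitely generated the claim then holds by formal
 \'etaleness.

 In general, the points of a $p$-divisible group that vanish modulo
 $\fn$ are killed by Frobenius, and so by $p$.  Drinfeld's
 argument~\cite[Lemma 1.1.3]{Ka} thus shows that homomorphisms are
 determined by their reductions modulo $\fn$, and that $p$ times any
 homomorphism over $B/\fn$ lifts.  Given a point $x_0\in X(B/\fn)$ and
 an isomorphism $\rho_0$, lift $x_0$ to $B$ and lift $p\rho_0$ to
 $\rho'$.  By finite presentation, $\rho'$ kills the $p$-torsion modulo
 some finitely generated ideal $\fn_0\leq\fn$.  Then $\rho'/p$ gives a
 lift to $Z(B/\fn_0)$, and hence to $Z(B)$.  Any two lifts agree modulo
 some such $\fn_0$, so they are equal.

 The claim shows that Frobenius acts bijectively on $Z(B)$ whenever it
 is surjective on $B$.  Such rings form a basis for the flat topology,
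 so $Z$ is perfect.
\end{proof}

\begin{definition}
 Let $\CC$ be the category of pairs $c=(C,G)$, where $C$ is the
 quotient of a perfect ring by a finitely generated ideal, and $G$ is a
 $p$-divisible group over $C$ that can be pulled back from $X$.  (We
 bound the cardinality of $C$.)  Let $A_c$ be the inverse limit of $C$
 under Frobenius, so that $C=A_c/\fa$ with $\fa$ finitely generated and
 $A_c$ complete at $\fa$.  Let $\Def_c(B)$ classify a $p$-divisible
 group $G'$ over $B$, together with a map $C\to\pi_0(B)/\fn$ and an
 identification of $G$ with $G'$ over $\pi_0(B)/\fn$.  Here we take the
 colimit over finitely generated ideals of definition $\fn$, as
 in~\cite[Section 3.1]{Lu}.
\end{definition}

The category $\CC$ is closed under \'etale extensions of $C$.  It also
has binary coproducts, given by $\spec C\times_\CB\spec C'$.  Indeed,
lift the two maps to $X$ over perfect rings $A$ and $A'$.  Then
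$\spec A\times_\CB\spec A'=\spec A\times_X(X\times_\CB\spec A')$, which
is cut out by finitely many equations in a perfect affine scheme by
Lemma~\ref{lem-perfect}.  Clearly $\Def$ takes these coproducts to fibre
products over $\CB$.

\begin{proposition}\label{prop-R}
 The functor $\Def_c$ is represented by a complete adic $E_\infty$ ring.
 Its completed orientation classifier $R_c$ is an $S_{A_c}$-algebra,
 functorial in $c$.  It is even, with $\pi_{2t}R_c=\om^t$ and
 $\pi_0R_c\simeq W(A_c)\psb{y_1,\ldots,y_{N-1}}$, and
 $\spf\pi_0R_c$ is the restriction of $\Def_c$ to discrete rings.
\end{proposition}
\begin{proof}
 Put $A=A_c$ and choose $x\colon\spec A\to X$ inducing $G$ over $C$.  By
 the universal property of $S_A$, continuous maps $S_A\to B$ are the
 same as maps $C\to\pi_0(B)/\fn$, in the colimit over $\fn$.  Combine
 this with the universal property of $R_X^{un}$.  We see that $\Def_c$
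 is represented by the completion of $R^{un}_X\wedge S_A$ along the
 kernel $\fm$ of its map to $C$.  Orientation classifiers commute with
 base change, so $R_c$ is the completion of $R_X\wedge S_A$.  The graph
 of $x$ is open and closed in the locus defined by the regular sequence
 consisting of $p$ and the elements $y_i=x_i-[x^*x_i]$.  Completing along
 the graph gives the stated homotopy groups, and these are already
 complete at $\fa$.
\end{proof}

We write $\Gamma_\fm$ for local cohomology, and put
\begin{equation}\label{eq-I}
 \CI_c=\Hom_{S_A}(\Gamma_\fm R_c,\,I\wedge S_A),\qquad A=A_c.
\end{equation}

\begin{proposition}\label{prop-I}
 The $R_c$-module $\CI_c$ is functorial in $c$.  There are natural
 isomorphisms $\pi_{2t-N}\CI_c=\om^t\otimes\LL^{-1}$, and the other
 homotopy groups vanish.  In particular $\CI_c$ is invertible.
\end{proposition}
\begin{proof}
 Let $\Lambda$ denote completion at $(p,[\fa])$.  We can rewrite $\CI_c$
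 as $\Hom_{S_A}(\Lambda\Gamma_\fm R_c,\Lambda(I\wedge S_A))$.  Both
 arguments are functors of $c$; the first is the fibre of the unit of an
 idempotent algebra in $\Lambda$-complete $R_c$-modules.  Both are
 compatible with completed base change in $S_A$, by the construction of
 $R_c$.  Thus $\CI_c$ is the value at $c$ of the internal $\Hom$ of these
 two functors, which makes it functorial.

 As $H\Z$ has finite type and $I\wedge S_A$ is bounded above, we have
 $\Hom_{S_A}(WA,I\wedge S_A)=WA/p^\infty$.  The homotopy groups of
 $\Gamma_{(p,y)}R_c$ are $H^N_{(p,y)}(\pi_{*+N}R_c)$.  These lie in a
 single parity and are summands of sums of copies of $WA/p^\infty$.  We
 also have $R\Hom_{WA}(WA/p^\infty,WA/p^\infty)=WA$.  The Postnikov
 filtration and the residue pairing therefore give
 \[ \pi_s\Hom_{S_A}(\Gamma_{(p,y)}R_c,I\wedge S_A)=
    \Omega^{N-1}\otimes\pi_{s-N}R_c, \]
 where $\Omega^{N-1}$ denotes continuous top forms relative to $WA$.
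 These groups are complete at $\fa$, so replacing $(p,y)$ by $\fm$ does
 not change them.  The identification is natural by invariance of
 residues, as in~\cite[Proposition 18]{St}.

 The Kodaira-Spencer isomorphism is
 $\Omega^1=\om\otimes\om_{G^\vee}$.  The Hodge filtration shows that the
 determinant of the Dieudonn\'e crystal is
 $\om\otimes(\det\om_{G^\vee})^{-1}$.  With the operator $\pm\det(F)/p$
 this determinant is a unit-root crystal, so it is $\LL\otimes\OO$.
 Thus $\Omega^{N-1}=\om^N\otimes\LL^{-1}$, as required.
\end{proof}

\medskip

We now come to the cohomological calculation.  Let $Q_j\to\CB$ be the
stack of null-homotopies of $\dl(G)$ in $Y_j$.  \'Etale locally on
$\CB$ it is a product with the space $\Omega Y_j$.  Let $\CM$ be the
stack of formal groups, and map $\CB$ to $\CM$ by formal completion.  For
a quasicoherent sheaf $\CF$ on $\CM$ we put
$R\Gamma(Q,\CF)=\colim_jR\Gamma(Q_j,\CF)$.  We begin with the fibres of
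$Q_j\to\CM$.

\begin{lemma}\label{lem-fibre}
 Given $h$, the following hold for all sufficiently large $r$.
 \begin{itemize}
  \item[(a)] Let $\Phi_j$ be the fibre of $BGL_r(\Zp)\to Y_j$, the group
   being discrete, and let $\Lambda$ be any $\Z/p^i$-module.  Then the
   cone of $\Lambda\to\colim_jC^*(\Phi_j;\Lambda)$ has no cohomology
   below degree $h$.
  \item[(b)] Let $m\geq1$, and let $\CH$ be the group scheme over $\F$ of
   automorphisms of $\HH_m\oplus(\QZp)^r$ that fix $\HH_m$ pointwise.
   Let $\Phi_j\to B\CH$ be the stack of null-homotopies of $\dl$ in
   $Y_j$.  Then the cone of $\F\to\colim_jR\Gamma(\Phi_j,\OO)$ has no
   cohomology below degree $h$.
 \end{itemize}
\end{lemma}
\begin{proof}
 All isomorphisms in this proof hold in a range of degrees that tends to
 infinity with $r$.  We use two theorems about a commutative local ring
 $B$ and a functor $\mathcal P$ of finite degree $d$ on free
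 $B$-modules.  The group $H_s(GL_r(B);\mathcal P(B^r))$ is independent
 of $r$ once $r$ exceeds a bound depending only on $s$ and
 $d$~\cite{vdK}, and the stable value is zero if
 $\mathcal P(0)=0$~\cite{Be}.

 The first theorem shows that $H^*(Y;\Fp)$ is the cohomology of the
 discrete group $GL_r(\Zp)$, and it is finite in each degree.  It is also
 the continuous cohomology $\colim_iH^*(GL_r(\Z/p^i);\Fp)$, because
 $\kk$ is the inverse limit of the spectra
 $\tau_{\geq1}K(\Z/p^i)^\wedge_p$, which have finite homotopy
 groups~\cite{HM1}.

 We have $\CH=U\rtimes GL_r(\Zp)$, where $U=(T_p\HH_m)^r$ and the second
 factor is profinite.  The Cartier dual of $U$ is $(\HH_m^\vee)^r$, which
 is smooth of dimension $(m-1)r$.  Thus $H^d(U;\OO)$ is the $d$'th
 exterior power of a sum of copies of the standard representation of
 $GL_r(\Fp)$, with scalars extended to $\F$.  For $d>0$ it has no
 continuous cohomology, by the two theorems applied to the rings
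 $\Z/p^i$.  It follows that $H^*(B\CH;\OO)$ restricts isomorphically to
 the cohomology of the discrete group.  As $\dl$ restricts to the
 standard class there, we conclude that
 $H^*(Y;\F)\simeq H^*(B\CH;\OO)$.

 In both cases, then, pullback from $Y$ is an isomorphism in a range.
 (In~(a) we may assume that $p\Lambda=0$.)  The same follows for
 coefficients in any complex of local systems on $Y_j$ with finite mod
 $p$ cohomology sheaves in nonnegative degrees, since $\pi_1Y_j$ is a
 $p$-group and so acts unipotently.  Apply this to the direct image of
 $\Fp$ from the base point of $Y_j$.  On one side we get the cohomology
 of $\Phi_j$.  On the other we get the cohomology of the fibre of
 $Y\to Y_j$, whose colimit over $j$ is that of a point.
\end{proof}

\begin{proposition}\label{prop-Q}
 Given $h$, if $N$ is sufficiently large then
 $H^s(\CM,\om^t/p^i)\to H^s(Q,\om^t/p^i)$ is an isomorphism for all
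 $s<h$ and all $t$ and $i$.  In particular, the target vanishes for
 $t<s<h$.
\end{proposition}
\begin{proof}
 Let $\Delta(\CF)$ be the cone of $R\Gamma(\CM,\CF)\to R\Gamma(Q,\CF)$.
 It can be computed with \v{C}ech complexes of affine flat covers, so it
 is exact and commutes with filtered colimits.  Put
 $I_m=(p,v_1,\ldots,v_{m-1})$.  For $m\leq N$ this is generated by a
 regular sequence on $\tilde X$, so $\Delta(\om^t/I_m)$ lies in degrees
 $\geq-1$.

 We claim that $\Delta(v_m^{-1}\om^t/I_m)$ lies in degrees $\geq h$ for
 $1\leq m\leq h+1$.  This complex is the analogous cone over the stratum
 of height exactly $m$ in $\CM$.  That stratum has the flat cover
 $\spec\F$, classifying $\HH_m$.  By flat base change and descent it is
 enough to treat the fibre over $\spec\F$.  A point of $\CB$ with formal
 group $\HH_m$ is an extension of an \'etale group of height $r=N-m$ by
 $\HH_m$~\cite[II.4.9]{Me}.  Locally in the flat topology the \'etale
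 group is constant and the extension splits.  So the fibre of $\CB$ is
 the stack $B\CH$ of Lemma~\ref{lem-fibre}(b), and the claim follows.

 Now use the chromatic sequence
 \[ 0\to\om^t/I_m\to v_m^{-1}\om^t/I_m\to\om^t/(I_m,v_m^\infty)\to0. \]
 The last term is a filtered colimit of iterated extensions of sheaves
 $\om^{t'}/I_{m+1}$.  By descending induction from $m=h+2$, the complex
 $\Delta(\om^t/I_m)$ lies in degrees $\geq h+1-m$ for all $t$.  The case
 $m=1$ and induction on $i$ give the isomorphism.  Finally, the
 normalised cobar complex of $MU_*MU$ vanishes in cohomological degree
 $s$ and internal degree $2t$ when $t<s$.
\end{proof}

Put $\CI'_c=\Sigma^N\CI_c\wedge S\langle\bL\rangle$.  We regard $Q_j$ as
a functor on $\CC$.  A \emph{section} over $Q_j$ of a spectrum-valued
functor on $\CC$ means a natural map to it from $\Sigma^\infty_+Q_j$.

\begin{corollary}\label{cor-section}
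 Given $h$, let $N$ be sufficiently large.  Then for each $i$ there
 exist $j$ and a section of $\tau_{[0,h]}(\CI'/p^i)$ over $Q_j$ that
 generates $\pi_0$ at every point.
\end{corollary}
\begin{proof}
 We first show that the spectrum of sections of $c\mapsto\pi_{2t}R_c/p^i$
 over $Q_j$ is $R\Gamma(Q_j,\om^t/p^i)$.  The map
 $\colim_c\Def_c\to\CB$ of fpqc stacks on discrete rings is a
 monomorphism, because $\Def$ takes coproducts in $\CC$ to fibre
 products.  It is also an epimorphism.  Indeed, if $c$ is the perfection
 of $X$, then the flat cover of $\tilde X$ obtained by adjoining all
 $p$-power roots of the $x_i$ lifts to $\Def_c$.  Hence
 \[ R\Gamma(Q_j,\om^t/p^i)=
     \lim_cR\Gamma(Q_j\times_\CB\Def_c,\om^t/p^i). \]
 The spectrum of sections is likewise the limit over $c$ of the sections
 over $Q_j$ restricted to objects under $c$.  The terms of both limits
 satisfy \'etale descent in $c$.  Locally $Q_j$ is constant, and then both
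 terms are $C^*(\Omega Y_j;\pi_{2t}R_c/p^i)$.

 For large $j$, a point of $Q_j$ trivialises the pro-$p$ part of $\LL$
 modulo $p^i$.  Proposition~\ref{prop-I} then identifies
 $\pi_{2t}(\CI'/p^i)$ with $\om^t/p^i$ over $Q_j$, and the odd groups
 vanish.  We lift the section $1$ of $\pi_0$ up the Postnikov tower.  The
 obstructions lie in $H^{2t+1}(Q_j,\om^t/p^i)$ with $0<2t\leq h$.  By
 Proposition~\ref{prop-Q}, each of them vanishes after increasing $j$.
\end{proof}

\medskip

We next return to height $n$.  Let $\CA$ be the category of pairs
$a=(A,G)$ isomorphic to $(C(T,\F),\HH_n)$ for some profinite set $T$.
Let $R_a\simeq C(T,\bE)$ be the associated Lubin-Tate spectrum, and
define $\CI_a$ by~\eqref{eq-I}.  The proof of Proposition~\ref{prop-I}
applies to $\CI_a$.  Limits over $\CA$ are computed on the \v{C}ech nerve
of $(\F,\HH_n)$, so they are continuous homotopy fixed points for $\bG$.
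For a lattice $L$ of rank $r=N-n$ put
\[ c(a,L)=(A,\,G\oplus\Hom(L,\QZp))\in\CC. \]
This defines a functor on $\CA\times BGL_r(\Zp)$, where the group is
discrete.

\begin{lemma}\label{lem-split}
 For $c=c(a,L)$ there are natural equivalences
 $R_c\simeq R_a^{B\TT_L}$ and
 $R_a\wedge_{R_c}\CI_c\simeq\CI_a\wedge S^{-L}$.
\end{lemma}
\begin{proof}
 The first is the Serre-Tate description of the deformation space;
 compare~\cite[Section 6.2]{Lu}.  The orientation identifies the formal
 group over $R_a$ with $\spf R_a^{K(\Zp,2)}$.  Over
 $R'=R_a^{K(L,2)}$ we therefore have a tautological homomorphism from
 $L^\vee$ to that group.  Pushing out the extension
 $L^\vee\to L^\vee[1/p]\to\Hom(L,\QZp)$ along it gives an oriented
 deformation of $c$, and so a natural map $R_c\to R'$.  This is an
 isomorphism on $\pi_0$ by classical Serre-Tate theory, and hence an
 equivalence.

 Write $R=R_a$ and $\TT=\TT_L$.  The local system $R^\TT$ on $B\TT$ lies
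 in the thick subcategory generated by the constant system $R$, and
 $(-)^{h\TT}$ is a fully faithful functor from that subcategory to
 $R'$-modules.  Thus $R=(R^\TT)^{h\TT}$ is a perfect $R'$-module, and
 \[ \Hom_{R'}(R,R')=(R\wedge\TT_+)^{h\TT}=R\wedge S^L. \]
 We have $R\wedge_{R'}\Gamma_\fm R'=\Gamma_\fm R$, so
 $\Hom_{R'}(R,\CI_c)=\CI_a$ by adjunction.  As $R$ is perfect, the left
 side is $S^L\wedge(R\wedge_{R'}\CI_c)$.
\end{proof}

We fix a tower $\{V_l\}$ of generalised Moore spectra of type $n$, so
that $Z=\lim_lZ\wedge V_l$ for every $K(n)$-local spectrum $Z$, and
$MS=\colim_lL_nV_l^\vee$; see~\cite[Sections 4 and 7]{HS}.

\begin{lemma}\label{lem-recognise}
 Let $Z$ be invertible, with $\bE_*Z$ even.  Suppose that for each $i$
 some element of $\pi_0(Z\wedge S_\F/p^i)$ has nonzero image in
 $\bE_0(Z)/\fm$.  Then $Z\simeq\hS$.
\end{lemma}
\begin{proof}
 The group $\pi_0(Z\wedge V_l)$ is finite, and tensoring it with $W\F$
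 gives $\pi_0(Z\wedge V_l\wedge S_\F)$.  So the elements of
 $\pi_0(Z\wedge V_l)$ with nonzero image in $\bE_0(Z)/\fm$ form a
 nonempty finite set.  A point in the inverse limit of these sets gives
 an $\bE$-homology isomorphism $\hS\to Z$.
\end{proof}

\begin{proposition}\label{prop-key}
 The invertible spectrum $Z=(\CI\wedge S^\dl)^{h\bG}$ is equivalent to
 $\hS$.
\end{proposition}
\begin{proof}
 Put $\CW_a=\CI_a\wedge S^\dl=R_a\wedge Z$, which is even.  The
 $\bE$-based Adams tower in the $K(n)$-local category is nilpotent, as in
 the proof of~\cite[Corollary 15]{St}.  We can therefore choose $h$ so
 that, for any $K(n)$-local spectrum, a class on the zero line that
 survives to $E_h$ is represented by a homotopy class.  Fix $i$, and take
 $N$ large.  By Lemma~\ref{lem-recognise} it suffices to find a section
 of $\tau_{[0,h]}(\CW/p^i)$ over $\CA$ that generates $\pi_0$.

 Let $Q'_j$ be the restriction of $Q_j$ to $\CA\times BGL_r(\Zp)$.  Its
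 points are triples consisting of $a$, $L$ and a null-homotopy of
 $\dl(a)+[L]$ in $Y_j$.  By Lemma~\ref{lem-split} and the definition of
 $S^\dl$ we have
 \[ R_a\wedge_{R_c}\CI'_c\simeq\CW_a\wedge\xi,\qquad
    \xi=J(\dl(a)+[L])^{-1}. \]
 Corollary~\ref{cor-section} thus gives a generating section of
 $\tau_{[0,h]}(\CW\wedge\xi/p^i)$ over $Q'_j$.

 The spectrum $\tau_{\leq h}(S/p^i)$ has a $\pi$-finite space of
 automorphisms, so the map from $Y$ to its classifying space factors
 through some $Y_j$.  After increasing $j$, it follows that
 $\tau_{\leq h}(\xi/p^i)$ is trivialised over $Q'_j$.  As $\CW_a$ is even
 and torsion-free, we have
 \[ \tau_{[0,h]}(\CW\wedge\xi/p^i)=
    \tau_{\leq h}\bigl(\tau_{\geq0}\CW\wedge\tau_{\leq h}(\xi/p^i)\bigr). \]
 So we obtain a generating section of $\tau_{[0,h]}(\CW/p^i)$ over
 $Q'_j$.

 Give $\CA$ the topology of finite disjoint unions of profinite sets.
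 Over each object $a$ the class $\dl(a)$ is null, so $Q'_j$ defines a
 locally constant sheaf on $\CA$ whose fibre is the space $\Phi_j$ of
 Lemma~\ref{lem-fibre}(a).  By that lemma, if $r$ is large then each
 homotopy sheaf of $\CW/p^i$ has the same cohomology on $\CA$ as in the
 colimit over the $Q'_j$, in degrees up to $h+2$.  After increasing $j$
 once more, our section therefore comes from $\CA$.
\end{proof}

It remains to pass from $\bE$ to the sphere.  We use Clausen's
theorem~\cite{Cl2} in the following form.  For sheaves of $p$-complete
spectra, the classifying stack of a $p$-adic Lie group is smooth, and its
dualising object is the sphere of the adjoint representation.  It is
also proper if the group is compact and has no $p$-torsion.

\begin{proposition}\label{prop-dual}
 We have $\hI\simeq(\CI\wedge S^\g)^{h\bG}$.
\end{proposition}
\begin{proof}
 Write $Z$ for the right hand side.  Formula~\eqref{eq-I} makes equal
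 sense over $A=C(T,\Fq)$ and is compatible with base change, so we may
 replace $\bE$ and $\bG$ by $E$ and $\GG$.  The trace from $\Fq$ to $\Fp$
 then allows us to replace $S_A$ by $S_T$ in that formula.  So if $V$ is
 a finite spectrum of type $n$, and $\CF$ is the sheaf $E\wedge V$ on
 $B\GG$, then $\CI\wedge V^\vee$ is the sheaf $\Hom(\CF,I)$.

 Choose a torsion-free open normal subgroup of $\GG$, with quotient $H$.
 The map $g\colon B\GG\to BH$ is smooth and proper with dualising object
 $S^\g$, so
 \[ \Hom(g_*\CF,I)\simeq g_*(\Hom(\CF,I)\wedge S^\g). \]
 Take homotopy fixed points for $H$.  On the right we get
 $Z\wedge V^\vee$.  On the left we get $\Hom((g_*\CF)_{hH},I)$.  Tate
 constructions vanish $K(n)$-locally and $V$ has type $n$, so
 $(g_*\CF)_{hH}=(g_*\CF)^{hH}=L_nV$.  Thus
 $\Hom(L_nV,I)\simeq Z\wedge V^\vee$, naturally in $V$.  Now put
 $V=V_l^\vee$ and take the limit over $l$.
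\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
 Proposition~\ref{prop-key} gives an equivariant equivalence
 $\CI\simeq\bE\wedge S^{-\dl}$, which we substitute into
 Proposition~\ref{prop-dual}.
\end{proof}

\medskip

We turn to Theorem~\ref{thm-P}, so $p$ is odd from now on.  Let $\xi$ be
the quotient of $S^\g\wedge S^{-\dl}$ by the sphere that defines
$S^{n^2-n}\wedge S\langle\det\rangle$, so that
$\bE\wedge P=\bE\wedge\xi$.  We restrict $\xi$ to $D^\times$, where it
has dimension zero and trivial orientation character.  Indeed,
$\det(\g)$ is trivial~\cite[Proposition 5]{St}, and $\LL^{-1}$ is the
reduced norm or its inverse.  Comparing the action of the centre with the
Hopkins-Gross formula shows that $\LL^{-1}=\det$.

We will need one construction in $K$-theory.  Let $\OO$ be a complete
discrete valuation ring with residue field $\F$ and uniformiser $\varpi$.
Resolving the reduction of a free module by multiplication by $\varpi$
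gives a null-homotopy of the composite $K(\OO)\to K(\F)\to K(\OO)$.  We
complete at $p$, so that $K(\F)=H\Zp$, and obtain a map of spectra
\[ \theta_\varpi\colon\tau_{\geq1}K(\OO)\to\Omega K(\OO). \]
It compares the null-homotopies coming from two lifts of the same
$\F$-module.  On passing to the fraction field it becomes multiplication
by the class $\pm\{\varpi\}$ in $K_1$.  We write $\partial$ for the
boundary map from $\Omega K(\OO)$ to the homotopy fixed points of an
automorphism of $\OO$.

Put $W=W\Fq$ and $\kk_W=\tau_{\geq1}K(W)^\wedge_p$.  Let $\DD_0$ be the
Dieudonn\'e module of $\HH_n$ over $\Fq$, which is a representation of
$D^\times$ of rank $n$ over $W$.

\begin{lemma}\label{lem-weights}
 Suppose that $p>2n$, and let $\rho$ be a virtual algebraic
 representation of $GL_n$ of rank zero and trivial determinant.  Then
 every map of spectra $\kk_W\to\bb$ annihilates the class of
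 $\rho(\DD_0)$ on $BD^\times$.
\end{lemma}
\begin{proof}
 The group $D^\times$ has no $p$-torsion, so its mod $p$ cohomology is
 finite and vanishes above degree $n^2$.  Let $\CR$ be the nilpotent ring
 of continuous homotopy classes $BD^\times\to\Omega^\infty\kk_W$.  Choose
 a primitive root $a$ modulo $p$.  The Adams operation $\psi^a$ is a
 stable operation on $\kk_W$~\cite{Ri}.  For $m\geq2$ it acts by $a^m$ on
 \[ \pi_{2m-1}\kk_W=H^1(W[1/p];\Zp(m))\quad\text{and}\quad
    \pi_{2m-2}\kk_W=H^2(W[1/p];\Zp(m)) \]
 (see~\cite{HM2}), and it acts by $a$ on $\pi_1$.  Its generalised
 eigenspaces modulo $p$ give splittings $\kk_W=\bigvee\kk^{(i)}$ and
 $\CR=\bigoplus\CR_i$, indexed by the weight $i\in\Z/(p-1)$, with
 $\CR_i\CR_j\subseteq\CR_{i+j}$.

 We first show that $\CR_i\CR_j=0$ for $1\leq i,j\leq n$.  The map from
 $\kk_W$ to the $K(1)$-local $K$-theory of $W[1/p]$ is injective on
 $\pi_1$ and bijective on higher homotopy groups, so it is injective on
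 $\CR$.  Thomason's multiplicative descent spectral
 sequence~\cite{Th} for the target starts from the groups
 $H^s(W[1/p];\widetilde{KU}{}^{-s}(BD^\times))$ with $0\leq s\leq2$,
 where $KU$ is $p$-completed.  In weight $i$, the composition factors of
 the coefficients are all $\Fp(i)$.  As $W$ is unramified, $H^0$ vanishes
 unless $i\equiv0$, and by local duality $H^2$ vanishes unless
 $i\equiv1$.  So $\CR_i$ and $\CR_j$ have filtration at least one, and
 their product has filtration two.  As $2\leq i+j\leq p-1$, the product
 is zero.

 Evaluation on $\DD_0$ is a ring map from the completed representation
 ring of $GL_n$ to $\Zp\oplus\CR$, commuting with $\psi^a$.  The source
 is $\Zp\psb{c_1,\ldots,c_n}$, where $c_i$ is the weight $i$ component of
 $\gamma^i$ of the reduced standard representation.  All products
 $c_ic_j$ map to zero, and the coefficient of $c_1$ in $\rho$ is zero
 because $\det\rho$ is trivial.  Thus $\rho(\DD_0)$ lies in
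 $\CR_2\oplus\cdots\oplus\CR_n$.

 It remains to show that $[\kk^{(i)},\tau_{\leq n^2}\bb]=0$ for
 $2\leq i\leq n$.  Put $e=2p-2$.  The homotopy groups of $\kk^{(i)}$ are
 free, and lie in degrees at least $3$ and congruent to $2i-1$ modulo
 $e$.  As $n^2<pe-1$, the groups $\pi_t\bb$ with $1<t\leq n^2$ are copies
 of $\Z/p$ in degrees divisible by $e$.  In this range $H^*(H\Zp;\Fp)$ is
 spanned by the operations $P^k$ and $\beta P^k$, whose degrees are
 congruent to $0$ or $1$ modulo $e$.  Since $1-2i$ is congruent to
 neither, the Postnikov towers show that there are no maps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-P}(a)]
 As $p\nmid n$, the transfer gives a retraction of $\kk\to\kk_W$.  So $J$
 extends over $\kk_W$, and we may compute with the images of $[\g]$ and
 $\dl$ there.

 For a continuous representation $L$, the spheres $S^L$ and
 $S^{\dl(\Hom(L,\QZp))}$ agree over $BD^\times$.  To see this, note that
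 they agree for the discrete group $GL_r(\Zp)$, whose cohomology agrees
 with the continuous cohomology in a stable range by the proof of
 Lemma~\ref{lem-fibre}.  We may add trivial summands to $L$ until that
 range exceeds $n^2+1$.  Now $W\otimes\g$ has finite index in
 $\End(\DD_0)$, and $K(\Fq)^\wedge_p=H\Zp$, so these two lattices have the
 same reduced class.  By Lemma~\ref{lem-weights} we have
 $S^\g\simeq S^{n^2}$ over $D^\times$.

 Lemma~\ref{lem-lang} holds equally for $\ph^n$ and $W$, and the image of
 $\dl$ in $\kk_W$ is given by iterating the defining path $n$ times.  We
 have $\DD=\DD_0\otimes W\F$ and $F^n=p\otimes\ph^n$.  The isomorphism
 $1\otimes\ph^n$ alone would give the reduced class $x$ of $\DD_0$.  The
 discrepancy is the loop formed by two null-homotopies of $[\DD/p]$.  One
 comes from the lift $\DD$.  The other comes from filtering $\DD/p$ by
 Frobenius twists of $\lambda$ and taking their Teichm\"uller lifts.
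 These lifts are characters of order prime to $p$, so their reduced
 classes vanish.  The image of $\dl$ is therefore
 $x\pm\partial\theta_p(x)$.

 In particular $J\dl=\Psi(x)$ for some map of spectra
 $\Psi\colon\kk_W\to\bb$.  By Lemma~\ref{lem-weights} we may replace $x$
 here by the reduced class of $\det\DD_0$.  So $\xi$ is pulled back along
 the surjection $\det\colon D^\times\to\Z_p^\times$.  It has trivial
 orientation character and $\Z_p^\times$ has cohomological dimension one
 at $p$, so $\xi$ is trivial over $D^\times$.  This gives a generator in
 the homotopy of $(\bE\wedge\xi)^{hD^\times}=P\wedge S_\F$, and
 Lemma~\ref{lem-recognise} shows that $P\simeq\hS$.
\end{proof}

For part~(b) we use the Wu class $w\in H^{2p-2}(-;\Fp)$ of a sphere that
is oriented modulo $p$.  It is defined by $P^1U=wU$, where $U$ is the Thom
class, and it is additive under smash products.  Recall also the cocycle
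$t_1$ of $D^\times$, with values in $\bE_{2p-2}/\fm$.  If $\Pi$ is a
uniformiser of $D$, then $t_1$ restricts to a homomorphism on $1+\Pi D$
with kernel $1+\Pi^2D$.

\begin{lemma}\label{lem-differential}
 If $n>1$ and $P\simeq\hS$, then $t_1w(\xi)=0$ in
 $H^{2p-1}(D^\times;\bE_{2p-2}/\fm)$.
\end{lemma}
\begin{proof}
 We have $H^0(D^\times;\bE_0)=W\F$ by~\cite[Lemmas 1.32 and 1.33]{BG}.
 The hypothesis thus implies that the Thom class is a permanent cycle in
 the homotopy fixed point spectral sequence of $\bE\wedge\xi$.  The
 central subgroup $\mu_{p-1}$ forces $E_2=E_{2p-1}$.

 Let $C$ be the cofibre of $S\to H\Zp$, so that
 $\tau_{\leq2p-1}C=\Sigma^{2p-2}H\Fp$.  For connectivity reasons the unit
 extends uniquely, and so equivariantly, to a map from the cofibration
 $S\to H\Zp\to C$ to the cofibration
 \[ \tau_{[0,2p-2]}\bE\to\tau_{[0,2p-4]}\bE\to
    \Sigma^{2p-1}H\bE_{2p-2}. \]
 The third component is given by an invariant element of $\bE_{2p-2}/p$
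 followed by the Bockstein $\beta$.  The first $k$-invariant of $BP$ shows
 that this element is a unit multiple of $v_1$.  After smashing with
 $\xi$, the Thom class maps to $\pm w(\xi)$ in $\Sigma^{2p-2}H\Fp$.  Its
 differential is therefore a unit multiple of $\beta(v_1w(\xi))$.  As
 $\eta_R(v_1)=v_1+pt_1$ and $v_1\in\fm\bE_*$, this reduces to
 $t_1w(\xi)$.
\end{proof}

We will detect this class on a group $C_p\times\Z\times\Z$.  Write
$H^*(C_p\times\Z;\Fp)=\Fp[x]\otimes\Lambda(y,z)$, where $\beta y=x$ and
$z$ comes from $\Z$.  For a sphere over $C_p\times\Z$ we then have
$w=w_0x^{p-1}+w_1x^{p-2}yz$ for some $w_0,w_1\in\Fp$.

\begin{lemma}\label{lem-euler}
 Let $L$ be a lattice with an action of $C_p\times\Z$ such that
 $L^{C_p}=0$, and suppose that the generator of $\Z$ has determinant
 $d\equiv1\pmod p$.  Then $w_1(S^L)=\pm(d-1)/p$.
\end{lemma}
\begin{proof}
 Let $2m$ be the rank.  The base point of $\TT_L$ and the collapse onto
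 the top cell give an equivariant map $S\to S^L$, and hence an Euler class
 $\epsilon$ of degree $2m$.  Over $C_p$ the lattice $L$ is a sum of
 copies of $\Zp[\zeta]$, so $\TT_L$ is the completion of a real torus.
 There $\epsilon$ is the Euler class of a real representation without
 fixed vectors, and is nonzero.  Up to a unit we thus have
 $\epsilon=x^m+bx^{m-1}yz$ modulo $p$.

 As $\epsilon$ lifts to $\Zp$-coefficients twisted by the determinant, we
 have $\beta\epsilon=\pm\frac{d-1}{p}z\epsilon$.  Hence
 $b=\pm(d-1)/p$.  Comparing coefficients in $P^1\epsilon=w\epsilon$ gives
 $w_0=m$ and $w_1+mb=(m-1)b$, so $w_1=-b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-P}(b)]
 The case $n=p-1$ is~\cite[Theorem 14.16]{BGHS}, so we assume that
 $n\geq2(p-1)$.  Embed the field $\KK=\Qp(\varpi)$, where $\varpi^n=-p$,
 in $D[1/p]$, and let $\OO_\KK$ be its ring of integers.  Then $\varpi$ is
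 a uniformiser of $D$, and $\KK$ contains a primitive $p$'th root of unity
 $\zeta\in1+\varpi^2\OO_\KK$.  Put $u=1-\varpi$ and $v=1-\varpi^2$.  As
 $n$ is even, the norm of $v$ is $(1+p)^2$.

 The elements $\zeta$, $v$ and $u$ give a homomorphism
 $C_p\times\Z\times\Z\to D^\times$.  The pullback of $t_1$ is nonzero on
 $u$ and zero on $\zeta$ and $v$.  By Lemma~\ref{lem-differential} and the
 K\"unneth theorem, it suffices to show that $w_1(\xi)\neq0$ on the group
 $C_p\times\Z$ generated by $\zeta$ and $v$.

 The determinant sphere is pulled back from $\Z_p^\times$, and the lattice
 $\g^{C_p}$ is pulled back from $\Z$, so their Wu classes vanish.  The
 vector space $(\g/\g^{C_p})[1/p]$ is a bimodule over $\KK$, so
 conjugation by $v$ has determinant one on it.  Lemma~\ref{lem-euler}
 gives $w_1(S^\g)=0$, and so $w_1(\xi)=-w_1(S^\dl)$.

 The module $\DD$ is free of rank one over $\OO=\OO_\KK\otimes W\F$, and
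 by Lang's theorem it has a basis in which $F=\varpi\ph$.  Our group acts
 on it by scalars, and acts trivially on $\lambda=\DD/\varpi$.  In
 defining the reduced class $\dl$ we may therefore replace the
 Teichm\"uller resolution of $\lambda$ by $\varpi\colon\OO\to\OO$ with the
 trivial action, since both are constant.  Let $\tau$ be the class of the
 rank one $\OO_\KK$-module $L$ on which our group acts by the same
 scalars.  Just as in part~(a), $\dl$ is the transfer from $\OO_\KK$ to
 $\Zp$ of $(\tau-1)\pm\partial\theta_\varpi(\tau-1)$.

 The suspension spectrum of $B(C_p\times\Z)_+$ splits as
 $BC_{p+}\vee\Sigma BC_{p+}$.  On the second summand $\tau$ is
 $\pm\chi\cdot\{v\}$, where $\chi$ is the restriction of $\tau$ to $C_p$.
 So the corresponding component of $\theta_\varpi(\tau-1)$ becomes
 $\pm\chi\cdot\{\varpi,v\}$ over $\OO[1/p]$.  That field has cohomological
 dimension one, so its $K_2$ is $p$-divisible and the symbol vanishes in
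 $p$-adic $K$-theory.  The fibre of $K(\OO)\to K(\OO[1/p])$ is $H\Zp$, so
 the component already vanishes over $\OO$.  It follows that $\dl-[L]$ is
 pulled back from $C_p$, and hence that $w_1(S^\dl)=w_1(S^L)$.  The
 determinant of $v$ on $L$ is $(1+p)^{\pm2}$, so this is nonzero by
 Lemma~\ref{lem-euler}.
\end{proof}

\begin{remark}
 We end by comparing our statements with earlier ones, and saying what is
 left open.  Taking Morava modules in Theorem~\ref{thm-main} recovers the
 Hopkins-Gross theorem, which is not used in its proof.
 Proposition~\ref{prop-key} says that the Gross-Hopkins dual of $E$ is
 $E\wedge S^{-\dl}$ equivariantly, after extending scalars to $\F$.  It is
 thus the counterpart of the formula $E\wedge S^{-\g}$ for the
 Spanier-Whitehead dual~\cite{BGHS,Cl2}.  Its restrictions to finite
 subgroups are the objects calculated in special cases
 in~\cite{BBS,HLS}.

 Theorem~\ref{thm-P}(a) replaces the quadratic condition $2p-1>n^2$ by a
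 linear one.  It concerns $P$ alone, and does not assert that the exotic
 Picard group vanishes.  If $p<2n$ and $p-1\nmid n$, then
 Theorem~\ref{thm-main} still identifies $P$, but we have not decided
 whether it is trivial.  The proof of Lemma~\ref{lem-weights} breaks down
 there because the products $c_ic_{p-i}$ have weight one, and so need not
 vanish.
\end{remark}

\end{document}
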